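\documentclass[11pt,a4paper]{article}
\usepackage[hmargin=2.5cm,vmargin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{thmMain}{Theorem}
\newtheorem*{corMain}{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title{Uniqueness of irreducible lattices in a product of two Kac-Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_1, G_2$ be complete Kac-Moody groups of simply laced type over finite fields, not both affine. Assume that the order and the characteristic of the fields are large compared with the ranks. We show that every irreducible lattice in $G_1\times G_2$ is the minimal Kac-Moody group acting on its twin building. In particular there is no such lattice unless $G_1\cong G_2$, and there is never a cocompact one. For these fields, this supplies the case of two factors in the arithmeticity theorem of P.-E.~Caprace and N.~Monod \cite{CM12}.
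\end{abstract}

\section{Introduction}

Let $A$ be an indecomposable generalized Cartan matrix which is simply laced and not of finite type. Let $\Lambda_A(q)$ be the simply connected minimal Kac-Moody group of type $A$ over $\F_q$, taken modulo its centre, and let $(X_+,X_-)$ be its twin building. The closures of $\Lambda_A(q)$ in $\Aut(X_+)$ and $\Aut(X_-)$ are two copies of a locally compact group $G_A(q)$, the complete Kac-Moody group of \cite{RR06}. Call a lattice in a direct product \textbf{irreducible} if it projects densely to each proper subproduct. If $q$ exceeds the size of $A$, then $\Lambda_A(q)$ is a non-uniform irreducible lattice in $G_A(q)\times G_A(q)$ \cite{Re99,CG03}. We prove that, over large fields and outside the affine case, there is no other.

\begin{thmMain}
Let $A_1,A_2$ be matrices as above, of size at most $n$ and not both affine. Let $q_1,q_2\geq (3n)^6$ be powers of primes $p_1,p_2>4n$. Suppose that $G_{A_1}(q_1)\times G_{A_2}(q_2)$ contains an irreducible lattice $\Gamma$. Then $q_1=q_2=q$, and $A_1=A_2=A$ up to a permutation of the indices. Moreover there are isomorphisms of topological groups $G_{A_i}(q_i)\to G_A(q)$ whose product maps $\Gamma$ onto $\Lambda_A(q)$.
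\end{thmMain}

The conclusion is an equality, with no passage to subgroups of finite index. In geometric terms, $\Gamma$ preserves a twinning between the two buildings (Proposition~\ref{prop:twin} below). The affine case has to be excluded: there $G_A(q)$ is a simple algebraic group over $\F_q(\!(t)\!)$, and every smooth projective curve over $\F_q$ with two marked rational points yields an irreducible lattice.

The closest earlier work is \cite{CM12}. Caprace and Monod show there that an irreducible lattice in a product of at least three simply laced Kac-Moody groups is $S$-arithmetic, the factors being affine. For two factors they prove that the lattice is either arithmetic or not residually finite, and in the latter case virtually simple if the fields are large. They do not determine the lattices of the second kind. Their result for three or more factors, the arithmeticity theorem of Margulis and Venkataramana \cite{Ma91,Ve88} and the theorem above add up to a complete list.

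\begin{corMain}
Let $\Gamma$ be an irreducible lattice in a product of $m\geq 2$ groups $G_A(q)$, with $n$, $p$ and $q$ bounded as in the theorem. Then either all factors are affine and $\Gamma$ is $S$-arithmetic, or $m=2$ and $\Gamma$ is the minimal Kac-Moody group.
\end{corMain}

In $\Lambda_A(q)$, the stabilizer of a pair of chambers of opposite signs is conjugate to an extension of one of the finite $p$-groups $U_w$ by the torus. Caprace \cite{Ca07} bounded the nilpotency degree of the groups $U_w$ by a reduction to affine parabolic subsystems; by the theorem, his bound applies to the finite $p$-subgroups of every irreducible lattice. Our proof recovers the twin building from such finite stabilizers, and it also goes through affine residues. The difficulty is that an arbitrary lattice is not known to have any torsion.

Following \cite[\S5.C]{CM12}, we intersect $\Gamma$ with an affine parabolic subgroup of the first factor. This produces a non-discrete subgroup of finite covolume in the second factor. The new ingredient is Lemma~\ref{lem:generic}, which describes how such a subgroup acts around a random chamber. It forces $\Gamma$ to contain a root group at a random pair of chambers. The same lemma then spreads this torsion along the Dynkin diagram, and M\"uhlherr's local characterization of twinnings \cite{Mu98} concludes the argument. Small fields, small characteristic and diagrams with multiple bonds are not covered.

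\section{Generic chambers and invariant twinnings}

\subsection{Definitions}

Fix $n\geq3$. All groups $G=G_A(q)$ below satisfy $|S|\leq n$, $p>4n$ and $q\geq(3n)^6$, where $S$ is the index set of $A=(a_{st})$. Two elements $s,t\in S$ are \textbf{adjacent} if $a_{st}=-1$. A subset of $S$ is \textbf{spherical} if its matrix is of finite type, and \textbf{affine} if its matrix is indecomposable of affine type. Every non-spherical subset contains an affine one, and an affine subset has at least three elements. The roots of a spherical subset have height less than $4n$, hence less than $p$.

A building is identified with its set of chambers, and automorphisms preserve types. We put $X=X_+$. We write $R_J(y)$ for the $J$-residue of a chamber $y$ and $\sigma_s(y)$ for its $s$-panel. Subscripts denote stabilizers. Let $c_\pm$ be the standard opposite chambers, $T$ the standard torus, $U_\alpha=\{x_\alpha(b)\mid b\in\F_q\}$ the real root groups and $U_+$ the group generated by the positive ones. We abbreviate $\pm\alpha_s$ to $\pm s$ in subscripts. The following facts are standard \cite{AB08,CR09,RR06,Mq18}.

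\begin{description}
\item[(F1)] The group $G$ is non-discrete, topologically simple and strongly transitive on $X$. The stabilizer of $c_+$ is the compact open group $T\ltimes\overline{U_+}$, where $\overline{U_+}$ is pro-$p$ and $T$ is abelian of order prime to $p$. We denote by $U(y)$ the corresponding normal pro-$p$ subgroup of $G_y$. Thus a pro-$p$ group fixing $y$ lies in $U(y)$, and a finite group fixing $y$ is solvable.

\item[(F2)] The group $U_+$ is generated by the $U_s$, $s\in S$ \cite{AM97}. For $J\subset S$ we have $U_+=U_J\ltimes U^J$. Here $U_J=\langle U_s\mid s\in J\rangle$ acts faithfully on $R_J(c_+)$. The group $U^J$ is the normal closure of the $U_s$ with $s\notin J$; it acts trivially on $R_J(c_+)$ and is normalized by $U_{-s}$ for $s\in J$.

\item[(F3)] For a residue $R$, let $U(R)=\bigcap_{z\in R}U(z)$, let $P^+(R)$ be the open subgroup generated by the $U(z)$ with $z\in R$, and let $L(R)$ be the group it induces on $R$. The kernel of $P^+(R)\to L(R)$ is compact. If $R$ is spherical, then $L(R)$ is a product of simple Chevalley groups over $\F_q$. In types $A_1$, $A_1\times A_1$ and $A_2$, the group $G_R$ acts on $R$ through $\PGL_2(q)$, $\PGL_2(q)^2$ and $\PGL_3(q)$ respectively. If $R$ is affine, then $L(R)=\GG_0(\F_q(\!(t)\!))^+$ for a split adjoint simple group $\GG_0$ of rank at least $2$, and $U(y)$ induces a maximal pro-$p$ subgroup of $L(R)$ for each $y\in R$.

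\item[(F4)] Let $\GG$ be an isotropic, adjoint, absolutely simple group over a local field $k$, whose simply connected covering is separable. Then $\GG(k)^+$ is simple, is open of finite index in $\GG(k)$, and is contained in every non-compact open subgroup of $\GG(k)$; see \cite[Ch.~I]{Ma91} and \cite{Pr82}.
\end{description}

From now on $\Gamma$ is an irreducible lattice in $G_1\times G_2$, where $G_i=G_{A_i}(q_i)$ has index set $S_i$ and building $X_i$, and $A_2$ is not affine. The intersection of $\Gamma$ with either factor is discrete and normal in that factor, hence trivial. We therefore regard $\Gamma$ as a dense subgroup of each $G_i$. Here is the geometric form of the theorem.

\begin{prop}\label{prop:twin}
We have $q_1=q_2$, and there is an isomorphism of diagrams $S_2\to S_1$ such that, with the types so identified, $\Gamma$ preserves a twinning between $X_1$ and $X_2$. Moreover $\Gamma$ is transitive on pairs of opposite chambers, and the stabilizer of such a pair has order prime to $p$.
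\end{prop}

We prove this in Sect.~\ref{sect:proof}. To deduce the theorem we use two results on thick twin buildings whose rank two residues are of type $A_2$ or $A_1\times A_1$. Let $E_r(c)$ be the union of the residues of rank at most $r$ containing $c$. First, if $(c,d)$ and $(c',d')$ are opposite pairs in two such twin buildings of the same type, then every isometry $E_2(c)\cup\{d\}\to E_2(c')\cup\{d'\}$ extends to an isometry of twin buildings \cite{MR95,Ro00}; see also \cite{BM23}. Second, an automorphism fixing $E_1(c)\cup\{d\}$ pointwise is trivial \cite[Theorem~1]{Ti92}.

\begin{proof}[Proof of the theorem]
Let $(x,y)$ be an opposite pair for the twinning of Proposition~\ref{prop:twin}. Put $A=A_1$ and $\Lambda=\Lambda_A(q)$, and identify $(X_1,x)$ with $(X_+,c_+)$. For $|J|\leq2$, let $z_J$ be the projection of $y$ to $R_J(x)$. It is opposite $x$ in that residue and determines the codistance from $y$ there. For $s\in J$, its projection to $\sigma_s(x)$ is $z_{\{s\}}$.

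The chamber $c_-$ defines a similar family. A product of simple root elements moves that family to one which agrees with $(z_J)$ on all panels, hence on all residues of type $A_1\times A_1$. Let $s,t$ be adjacent. The group $U_{\alpha_s+\alpha_t}$ is transitive on the chambers opposite $x$ in $R_{\{s,t\}}(x)$ with given projections to the two panels of $x$. It acts trivially on the other residues of rank at most $2$ containing $x$. So there is $u\in U_+$ such that $uc_-$ and $y$ have the same codistance to every chamber of $E_2(x)$.

By the extension theorem we may now identify the twin building $(X_1,X_2)$ with $(X_+,X_-)$, and $(x,y)$ with $(c_+,c_-)$. Then $G_1$ and $G_2$ become the closures of $\Gamma$ in $\Aut(X_+)$ and $\Aut(X_-)$. Both $\Gamma$ and $\Lambda$ are transitive on opposite pairs, so by the rigidity theorem both have finite index in the automorphism group of the twin building. Since $A$ is not affine, $\Lambda$ is an infinite simple group \cite{CR09}. Hence $\Lambda$ is a subgroup of finite index in $\Gamma$. As $G_1$ and $G_2$ are topologically simple, they are also the closures of $\Lambda$. Finally, $\Gamma_{c_+,c_-}$ is a subgroup of $T\ltimes\overline{U_+}$ of order prime to $p$ which contains $T$. It therefore equals $T$, and $\Gamma=\Lambda$.
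\end{proof}

\subsection{On closed subgroups and their local actions}

Let $Q$ be a closed subgroup of $G$. A panel $\sigma\cong\mathbb P^1(\F_q)$ is \textbf{full} for $Q$ if the group induced by $Q_\sigma$ on $\sigma$ contains $\PSL_2(q)$. We set
$$J_Q(y)=\{s\in S\mid \sigma_s(y)\text{ is full for }Q\}.$$
A \textbf{translation group} of $\sigma$ is a subgroup of order $q$ of $\PGL_2(q)$. It fixes one chamber and is regular on the others. By (F1), the $p$-elements induced by $Q_\sigma$ which fix $y\in\sigma$ are induced by $Q\cap U(y)$.

By Dickson's theorem, a subgroup of $\PGL_2(q)$ of order divisible by $p$ either fixes a point, or is conjugate to $\PSL_2(q_0)$ or $\PGL_2(q_0)$ for a subfield $\F_{q_0}$. So if it does not contain $\PSL_2(q)$, then its elements of order $p$ fix at most $\sqrt q+1$ points altogether. If it is non-solvable and contains a translation group, then it contains $\PSL_2(q)$.

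We begin with the analogous statement in rank two.

\begin{lem}\label{lem:plane}
Let $F\leq\PGL_3(q)$. Call a point of the projective plane full if its stabilizer in $F$ induces a group containing $\PSL_2(q)$ on the lines through it. Then exactly one of the following holds:
\begin{itemize}
\item[(a)] At most one point is full.
\item[(b)] $F$ fixes a line $\ell_\infty$ and contains the group $\F_q^2\rtimes\SL_2(q)$ of the complementary affine plane. In particular, all points off $\ell_\infty$ are full.
\item[(c)] $F$ contains $\PSL_3(q)$.
\end{itemize}
\end{lem}
\begin{proof}
Let $o$ be a full point. Its stabilizer in $\PGL_3(q)$ is $\F_q^2\rtimes\GL_2(q)$, and the image of $F_o$ in $\GL_2(q)$ contains $\SL_2(q)$. Choose an involution of $F_o$ above $-1$. By the Frattini argument, its centralizer in $F_o$ contains a complement $L_o\cong\SL_2(q)$ to $\F_q^2$. The group $L_o$ fixes a unique line $\ell_o$, and its orbits on points are $\{o\}$, $\ell_o$ and the remaining $q^2-1$ points.

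Suppose that $o'$ is a second full point. Then $F$ fixes no point. If $F$ fixes a line $\ell_\infty$, then $\ell_o=\ell_{o'}=\ell_\infty$. The central involutions of $L_o$ and $L_{o'}$ multiply to a non-trivial translation, whose $L_o$-conjugates are all the non-trivial translations. This is (b).

Otherwise choose $a\in F$ with $a\ell_o\neq\ell_o$. The large orbits of $L_o$ and $aL_oa\inv$ meet, so some $F$-orbit contains all points outside $(\{o\}\cup\ell_o)\cap(\{ao\}\cup a\ell_o)$. Its complement is an $F$-invariant set of at most three points. Being $L_o$-invariant it is contained in $\{o\}$, so it is empty. Hence all points are full and $F$ is flag-transitive. Since $L_o$ contains all elations with a certain centre and axis, $F$ contains all elations. This is (c).
\end{proof}

\begin{lem}\label{lem:full}
Let $J\subset J_Q(y)$ and $R=R_J(y)$. Then $Q\cap U(y)$ and $U(y)$ induce the same group on $R$, and $Q\cap P^+(R)$ induces $L(R)$.
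\end{lem}
\begin{proof}
We may assume $y=c_+$. Put $V=Q\cap U(y)$. Let $\chi\colon U(y)\to\F_q^J$ be given by the action on the panels $\sigma_s(y)$, $s\in J$. By (F2), $\chi$ is the Frattini quotient of the pro-$p$ group induced by $U(y)$ on $R$. So for the first assertion we need $\chi(V)=\F_q^J$.

Fix $s\in J$ and put $\sigma=\sigma_s(y)$. As $\sigma$ is full, $\chi(V)$ projects onto the $s$-th coordinate. The kernel of the action of $G_\sigma/U(\sigma)$ on $\sigma$ is central, so the image of $Q_\sigma$ in this group contains the image of $\SL_2(q)$. Hence $Q$ meets $\alpha_s^\vee(2)U(\sigma)$. An element of this intersection normalizes $V$. It multiplies the $s$-th coordinate of $\F_q^J$ by $4$, and each other coordinate by $1$ or $\frac12$. As $p>7$, the projection to the $s$-th coordinate is a polynomial over $\F_p$ in this operator. Thus $\chi(V)$ contains that coordinate, as required.

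The group $Q\cap P^+(R)$ acts transitively on each $\sigma_s(y)$, $s\in J$, hence on $R$. So the first assertion holds at every chamber of $R$, and the second follows.
\end{proof}

The next lemma carries the pointwise stabilizer of a spherical residue across a panel.

\begin{lem}\label{lem:transport}
Let $J\subset J_Q(y)$ be spherical, let $i\in S\setminus J$ and $\sigma=\sigma_i(y)$. Assume that $Q\cap U(y)$ fixes $\sigma$ pointwise, and that the group induced by $Q_\sigma$ on $\sigma$ contains the translation group fixing some chamber $y^+\neq y$. Then $M=Q\cap U(R_J(y))$ fixes $R_J(y')$ pointwise for all $y'\in\sigma\setminus\{y^+\}$.
\end{lem}
\begin{proof}
After conjugating, we have $y=c_+$ and $\sigma\setminus\{y^+\}=\{x_{-i}(c)y\mid c\in\F_q\}$. Put $R=R_J(y)$ and $V=Q\cap U(y)=Q\cap U(\sigma)$. For $g\in U(\sigma)$ and $c\in\F_q$, let $g(c)\in U_J$ be the automorphism of $R$ induced by $x_{-i}(c)\inv g\,x_{-i}(c)$. We must show that $g(c)=1$ for all $c$ when $g\in M$.

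\smallskip\emph{Step 1: the function $c\mapsto g(c)$ is polynomial.} By (F2), the group $U_+\cap U(\sigma)$ is generated by the elements $x_s(b)$ with $s\neq i$, and $x_{\alpha_s+\alpha_i}(b)$ with $s$ adjacent to $i$. It is dense in $U(\sigma)$. For these generators, $g(c)$ equals $x_s(b)$ and $x_s(\pm bc)$ respectively if $s\in J$, and $g(c)=1$ otherwise. Hence $g\mapsto g(\cdot)$ is a continuous homomorphism from $U(\sigma)$ to the finite group
$$\mathcal U=\Big\{\prod_\beta x_\beta(\varphi_\beta)\ \Big|\ \varphi_\beta\in\F_q[c],\ \deg\varphi_\beta\leq\hgt\beta\Big\},$$
where $\beta$ runs over the positive roots of $J$. All the degrees are less than $p$, so these polynomials are determined by their values.

\smallskip\emph{Step 2: if $g\in M$, then $g(c)\equiv1\bmod c^2$.} The group $Q_R$ normalizes $M$ and is transitive on $R$. Hence $g$ fixes pointwise every $i$-panel meeting $R$. Replacing $g$ by an element of $U_+$ with the same action on a large ball, we keep this property and the function $g(\cdot)$, and we obtain $g\in U^J$.

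Let $\g$ be the Kac-Moody algebra over $\F_q$, with root vectors $e_\beta,f_\beta$ and coroots $h_\beta$. Grade it by giving $\sum n_s\alpha_s$ the level $\sum_{s\notin J}n_s$. Since $g$ is a product of $U_J$-conjugates of elements $x_s(b)$ with $s\notin J$, there is $\xi\in\g$ of level $1$ such that $\Ad g-1-\ad\xi$ raises levels by at least $2$.

An element of $U_+$ acts on $\sigma$ as $x_i(b)$, where $bh_i$ is the Cartan component of the image of $f_i$. Apply this to $x_{-\beta}(a)\,g\,x_{-\beta}(a)\inv$, where $\beta$ is a positive root of $J$. This element acts trivially on $\sigma$. So the $\alpha_i$-component of $\Ad(x_{-\beta}(a))\xi$ vanishes for all $a\in\F_q$. That component is a polynomial in $a$ of degree at most $-\langle\alpha_i,\beta^\vee\rangle\leq\hgt\beta<q$. Its first two coefficients give
$$\xi_{\alpha_i}=0\qquad\text{and}\qquad[f_\beta,\xi_{\alpha_i+\beta}]=0.$$
For $\eta$ of weight $\alpha_i+\beta$, write $[f_\beta,\eta]=\lambda e_i$ and $[f_i,\eta]=\mu e_\beta$. Then $\lambda=-\mu$: in characteristic zero this is the invariance of the bilinear form, and the identity passes to the integral form. Hence $[f_i,\xi_{\alpha_i+\beta}]=0$. The other components of $\xi$ commute with $f_i$ for reasons of weight. Thus $[\xi,f_i]=0$.

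Now regard $c$ as an indeterminate. The operator $\Ad(x_{-i}(c)\inv g\,x_{-i}(c))$ induces $\Ad g(c)$ on $(\g_{\geq0}/\g_{\geq1})\otimes\F_q[c]$, as one checks on the generators of Step~1. Modulo $c^2$, the induced operator is $1\pm c\,\ad[\xi,f_i]=1$. Since $[e_\beta,f_\beta]=h_\beta\neq0$ for each $\beta$, it follows that $g(c)\equiv1\bmod c^2$.

\smallskip\emph{Step 3: induction on the height.} Let $\mathcal U_m$ consist of the elements of $\mathcal U$ with $\varphi_\beta=0$ whenever $\hgt\beta<m$. This is a central series. We view the class of an element in $\mathcal U_m/\mathcal U_{m+1}$ as a polynomial $\varphi$ with coefficients in $\mathfrak u_m=\bigoplus_{\hgt\beta=m}\F_q$. Let $\mathcal P$ be the $\F_p$-space of the classes of those $g(\cdot)$, $g\in V$, which lie in $\mathcal U_m$.

The space $\mathcal P$ is invariant under $\varphi(c)\mapsto\varphi(c+a)$ for $a\in\F_q$. Indeed, $Q$ contains an element $\kappa=x_{-i}(a)u$ with $u\in U(\sigma)$. It normalizes $V$, and $(\kappa\inv g\kappa)(c)=u(c)\inv g(c+a)u(c)$.

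Next, if $\varphi\in\mathcal P$ and $\varphi(0)=0$, then $\varphi'(0)=0$. To see this, let $g\in V$ represent $\varphi$. Then $g(0)$ lies in the $(m+1)$-th term of the lower central series of $U_J$. By Lemma~\ref{lem:full}, $V$ maps onto $U_J$. So there is $g_1$ in the $(m+1)$-th term of the lower central series of $V$ with $g_1(0)=g(0)\inv$. The element $gg_1$ lies in $M$ and also represents $\varphi$, and Step~2 applies.

Consequently there is an $\F_p$-linear endomorphism $\theta$ of $\mathfrak u_m$ with $\varphi'(0)=\theta(\varphi(0))$ for all $\varphi\in\mathcal P$. By translation invariance, $\varphi'(a)=\theta(\varphi(a))$ for all $a\in\F_p$. Write $\varphi=\sum\varphi_rc^r$. As $\deg\varphi<p$, we obtain $(r+1)\varphi_{r+1}=\theta(\varphi_r)$ for all $r$. Therefore $\varphi(0)=0$ implies $\varphi=0$. Thus, for $g\in M$, if $g(\cdot)\in\mathcal U_m$ then $g(\cdot)\in\mathcal U_{m+1}$. By induction $g(\cdot)=1$.
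\end{proof}

Now let $H$ be a closed subgroup of finite covolume in $G$. The invariant probability measure on $H\backslash G$ induces a probability measure on $H\backslash X$, which gives positive mass to each orbit. We speak of a \textbf{random chamber} $y$, and write $\E$ for expectation. Replacing $y$ by a uniformly chosen chamber of $R_J(y)$, with $J$ spherical, does not change its law. We denote by $y_s$ a uniformly chosen chamber of $\sigma_s(y)$.

The following estimate is of the kind introduced by Garland \cite{Ga73}; compare \cite{DJ02,Ka11}.

\begin{lem}\label{lem:gap}
Let $H$ act unitarily on a Hilbert space $\mathcal V$ without non-zero invariant vectors, and let $f\colon X\to\mathcal V$ be bounded and equivariant. Then
$$\E\|f(y)\|^2\leq\sum_{s\in S}\E\|f(y)-f(y_s)\|^2.$$
\end{lem}
\begin{proof}
On the Hilbert space of square-integrable equivariant maps, let $D_s$ be the identity minus the average over $s$-panels. It is an orthogonal projection, and $\langle D_sf,f\rangle=\frac12\E\|f(y)-f(y_s)\|^2$. On a residue of type $\{s,t\}$, the eigenvalues of $D_s+D_t$ lie in $\{0,\,1,\,2,\,1\pm\sqrt q/(q+1)\}$. Hence $(D_s+D_t)^2\geq(1-q^{-1/2})(D_s+D_t)$, that is, $D_sD_t+D_tD_s\geq-q^{-1/2}(D_s+D_t)$. For $D=\sum_sD_s$ this gives $D^2\geq(1-nq^{-1/2})D\geq\frac12D$. An element of $\ker D$ is a constant map with invariant value, so it is zero. Thus $D\geq\frac12$.
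\end{proof}

Taking $H=G$ and $f(gc_+)=gv$, with $v$ fixed by $G_{c_+}$, we recover the fact that $G$ has property~(T). The next lemma is a case of the geometric Borel density theorem of \cite{CM09}.

\begin{lem}\label{lem:density}
A non-trivial subgroup of $G$ which fixes a chamber has infinitely many $H$-conjugates.
\end{lem}
\begin{proof}
Suppose not, and let $C$ be the set of chambers fixed by the subgroup. Then $C$ is convex and $\varnothing\neq C\neq X$. Its stabilizer in $H$ is closed of finite index, so we may assume that $H$ preserves $C$. Choose $s$-adjacent chambers $y\in C$ and $y'\notin C$. Let $\mathbf w$ be a word beginning with $s$ and containing each element of $S$ once. All its powers are reduced \cite{Sp09}. Consider a random gallery of type $\mathbf{www}\cdots$ starting at $y$, each step going uniformly to a different chamber of the relevant panel. Each step preserves the probability measure on $H\backslash X$. By Poincar\'e recurrence, the gallery almost surely returns to $Hy\subset C$. But it is minimal, and with probability $1/q$ it passes through $y'$. This contradicts convexity.
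\end{proof}

Let $Q$ be a closed normal subgroup of $H$. For an ordered pair $(s,t)$ of adjacent types, view $R_{\{s,t\}}(y)$ as a projective plane whose points are the $s$-panels and whose lines are the $t$-panels. Lemma~\ref{lem:plane} applies to the group which the stabilizer in $Q$ induces on this plane. We call $y$ \textbf{regular} for $Q$ if the following conditions hold:
\begin{description}
\item[(R1)] Each panel of $y$ is either full for $Q$ or fixed pointwise by $Q\cap U(y)$.
\item[(R2)] For each ordered adjacent pair $(s,t)$, the point $\sigma_s(y)$ is not full in case (a), and does not lie on $\ell_\infty$ in case (b).
\end{description}
A regular chamber $y$ is \textbf{generic} for $Q$ if either $J=J_Q(y)$ is non-spherical, or $Q\cap U(y)$ acts faithfully on $R_J(y)$. When $Q$ is a lattice, we take $H=Q$.

\begin{lem}\label{lem:generic}
A random chamber is generic for $Q$ with probability at least $1-9n^2/\sqrt q$.
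\end{lem}
\begin{proof}
In each panel, (R1) fails for at most $\sqrt q+1$ chambers. In each plane, (R2) fails for at most a proportion $1/q$ of the chambers. So $y$ fails to be regular with probability at most $n/\sqrt q+n^2/q\leq2n/\sqrt q$.

Let $M(y)=Q\cap U(R_{J_Q(y)}(y))$. Let $\mathcal V$ have an orthonormal basis $(\delta_M)$ indexed by the non-trivial subgroups of $G$ which fix a chamber, with $H$ acting by conjugation. By Lemma~\ref{lem:density} there is no invariant vector. Put $f(y)=\delta_{M(y)}$ if $J_Q(y)$ is spherical and $M(y)\neq1$, and $f(y)=0$ otherwise. We show that $f(y)=f(y')$ whenever $y$ and $y'$ are regular and $i$-adjacent.

First, $J_Q(y)=J_Q(y')$. For a type $s$ adjacent to $i$, this follows from (R2) and Lemma~\ref{lem:plane}. Let $s\neq i$ be non-adjacent to $i$, and suppose that $\sigma_s(y)$ is full. The stabilizer of $\sigma_s(y)$ acts on the residue $\sigma_s(y)\times\sigma_i(y)$, with solvable image on the second factor. So it induces a group containing $\PSL_2(q)\times1$, and $\sigma_s(y')$ is full.

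Write $J=J_Q(y)$. We may assume that $J$ is spherical and $i\notin J$, for otherwise $f(y)=f(y')$ by definition. By (R1), the group $Q\cap U(y)$ fixes $\sigma_i(y)$ pointwise. If $i$ is adjacent to no element of $J$, then $M(y)$ fixes $R_{J\cup\{i\}}(y)=R_J(y)\times\sigma_i(y)$ pointwise. If $i$ is adjacent to $s\in J$, consider the plane attached to $(s,i)$. The point $\sigma_s(y)$ is full and the line $\sigma_i(y)$ is not, so we are in case (b). The points of $y$ and $y'$ lie off $\ell_\infty$. Thus Lemma~\ref{lem:transport} applies, with $y^+$ the chamber of $\sigma_i(y)$ whose point is on $\ell_\infty$. In both cases $M(y)$ fixes $R_J(y')$ pointwise, so $M(y)\subset M(y')$. By symmetry they are equal.

Therefore $\E\|f(y)-f(y_i)\|^2\leq2\cdot2\cdot2n/\sqrt q$ for each $i$. By Lemma~\ref{lem:gap}, we have $f(y)\neq0$ with probability at most $8n^2/\sqrt q$. Since $2n\leq n^2$, the lemma follows.
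\end{proof}

We now return to $\Gamma$. If $P$ is an open subgroup of $G_1$, then $\Gamma\cap(P\times G_2)$ is a lattice in $P\times G_2$. So the closure of its image in $G_2$ has finite covolume, and this image is a lattice when $P$ is compact. The last lemma is a variant of \cite[Theorem~5.20]{CM09}. We include a proof of the form we need.

\begin{lem}\label{lem:arith}
Let $R_1$ be an affine residue of $X_1$ and let $\Delta=\Gamma\cap(P^+(R_1)\times G_2)$. Let $N$ be the kernel of the action of $\Delta$ on $R_1$, and $H$ the closure of $\Delta$ in $G_2$. Then $N$ is a discrete normal subgroup of $H$, and $p_1=p_2$. Moreover there is a continuous open homomorphism
$$\psi\colon H\to\prod_{u\in\Sigma}\GG(K_u)$$
to a finite non-empty product of groups as in (F4), such that $\psi(H)$ contains $\prod_u\GG(K_u)^+$ and $Z=\ker\psi$ contains $N$ as a cocompact subgroup.
\end{lem}
\begin{proof}
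The group $N$ has relatively compact image in $G_1$, so it is discrete in $G_2$. It is normalized by $\Delta$, hence by $H$. Since $P^+(R_1)\times G_2$ has property~(T), the group $\Delta$ is finitely generated. Its image $\bar\Delta$ in $L(R_1)$ is dense. Fix $y\in X_2$ and put $\Delta_0=\Delta\cap U(y)$. Its image $\bar\Delta_0$ is a lattice in $L(R_1)$ commensurated by $\bar\Delta$.

Since $L(R_1)$ has rank at least $2$, the arithmeticity theorem \cite[Ch.~IX]{Ma91}, \cite{Ve88} applies. It provides a global field $K$ of characteristic $p_1$, a place $v$, an adjoint absolutely simple $K$-group $\GG$ of the same type as $\GG_0$, and an identification $L(R_1)=\GG(K_v)^+$, such that $\bar\Delta_0$ is commensurable with the group $\GG(\mathcal O)$ of points integral outside $v$. The simply connected covering of $\GG$ is separable because $p_1>4n$. By Zariski density, the commensurator of $\GG(\mathcal O)$ is $\GG(K)$, so $\bar\Delta\subset\GG(K)$.

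Let $\Sigma$ be the set of places $u\neq v$ at which $\bar\Delta$ is unbounded. As $\bar\Delta$ is finitely generated, it is integral at almost all places, and $\Sigma$ is finite. Let $\psi\colon\Delta\to\prod_{u\in\Sigma}\GG(K_u)$ be the natural map. Let $C$ and $\mathcal D$ be the closures of $\psi(\Delta_0)$ and $\psi(\Delta)$. The image of $\Delta\cap\psi\inv(C)$ in $\bar\Delta$ is bounded at all places other than $v$, so it is commensurable with $\GG(\mathcal O)$. Hence
\begin{equation}\label{eq:index}
[\Delta\cap\psi\inv(C):N\Delta_0]<\infty.
\end{equation}
In particular $\Sigma\neq\varnothing$, since $\bar\Delta$ is not discrete in $L(R_1)$.

The group $C$ is compact, and it is open by strong approximation \cite[Ch.~II, 6.8]{Ma91}. For $u\in\Sigma$, the open subgroup $\mathcal D\cap\GG(K_u)$ is normalized by the unbounded projection of $\mathcal D$. By (F4) it is non-compact and contains $\GG(K_u)^+$. It follows that $\mathcal D$ has no non-trivial compact normal subgroup. So the finite intersections of $\psi(\Delta)$-conjugates of $C$ form a basis of identity neighbourhoods in $\mathcal D$. Their preimages are open in $\Delta$ for the topology of $G_2$. Thus $\psi$ extends continuously to $H$.

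The extension maps $H\cap U(y)$ onto $C$, so it is open with image $\mathcal D$. The infinite group $C$ is pro-$p_2$ and virtually pro-$p_1$, whence $p_1=p_2$. By \eqref{eq:index} and density, the open subgroup $N(H\cap U(y))$ has finite index in $\psi\inv(C)$. Therefore $Z/N$ is compact.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:twin}}\label{sect:proof}

Fix an affine residue $R_1$ of $X_1$; if $A_1$ is affine, then $R_1=X_1$. Keep the notation of Lemma~\ref{lem:arith} and write $p=p_1=p_2$. The following observation will be used twice. Let $R$ be an affine residue of $X_2$, and let $Y$ be a closed subgroup of $P^+(R)$ which maps onto $L(R)$. Then every discrete normal subgroup of $Y$ acts trivially on $R$. Indeed, its image in the non-discrete simple group $L(R)$ is normal, and it is discrete because the kernel of $Y\to L(R)$ is compact.

\begin{claim}\label{cl:discrete}
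The group $Z$ is discrete. In particular $Z/N$ is finite.
\end{claim}

By Lemma~\ref{lem:generic}, some chamber $y$ is generic for $Z$. Suppose that $Z$ is not discrete. Then $Z\cap U(y)$ is infinite, so $J_Z(y)$ is non-spherical and contains an affine set $J$. Put $R=R_J(y)$. By Lemma~\ref{lem:full}, the group $Y=Z\cap P^+(R)$ maps onto $L(R)$. By the observation, this map factors through $Y/(Y\cap N)$. But that is an open subgroup of the compact group $Z/N$, whereas $L(R)$ is not compact.\qed

\medskip
Choose $u\in\Sigma$. Let $Q$ be the group of those elements of $\psi\inv(\GG(K_u)^+)$ which centralize $Z/N$. It is a closed normal subgroup of $H$, of finite index in $\psi\inv(\GG(K_u)^+)$. By (F4) we have $\psi(Q)=\GG(K_u)^+$. So $Q$ is not discrete, and $\psi$ induces an isomorphism of topological groups $Q/(Q\cap Z)\to\GG(K_u)^+$.

\begin{claim}\label{cl:torsion}
If $y\in X_2$ is generic for $Q$, then there is a panel $\sigma$ of $y$ such that the group induced by $N_\sigma$ on $\sigma$ contains a translation group.
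\end{claim}

As before, $J_Q(y)$ contains an affine set $J$. Put $R=R_J(y)$, $V=Q\cap U(y)$ and $Y=Q\cap P^+(R)$. Let $M$ be the compact kernel of the surjection $Y\to L(R)$. By the observation, $Y\cap Z\subset M$. So $\psi(Y)$ is a non-compact open subgroup of $\GG(K_u)^+$, and it equals $\GG(K_u)^+$ by (F4). Its compact normal subgroup $\psi(M)$ is trivial. Thus $M=Y\cap Z$ is finite, and $\psi$ identifies $L(R)$ with $\GG(K_u)^+$. By Lemma~\ref{lem:full} and (F3), $\psi(V)$ is a maximal pro-$p$ subgroup of $\GG(K_u)^+$.

Since $A_2$ is not affine, some $t\in S_2\setminus J$ is adjacent to some $s\in J$. Put $\sigma=\sigma_t(y)$. This panel is not full for $Q$. For otherwise, by Lemma~\ref{lem:full}, $V$ would induce the same group as $U(y)$ on $R_{J\cup\{t\}}(y)$. Infinitely many real roots of $J\cup\{t\}$ involve $\alpha_t$, so by (F2) the kernel of $V$ on $R$ would be infinite. But that kernel lies in $M$.

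As $y$ is regular, we have $V=Q\cap U(\sigma)$, and the plane attached to $(s,t)$ is in case (b), with the point $\sigma_s(y)$ off $\ell_\infty$. Let $y^+\in\sigma$ be the chamber at infinity. Identify $\sigma\setminus\{y^+\}$ with $\F_{q_2}$, taking $y$ as the origin. Each translation $z\mapsto z+z_0$ is induced by an element $\kappa\in Q\cap U(y^+)$. This element normalizes $V$ and lies in a pro-$p$ group. By maximality, $\psi(\kappa)\in\psi(V)$. Since $V$ acts trivially on $\sigma$, the translation is induced by some $b\in Z_\sigma$.

By case (b) again, some $a\in Q_\sigma$ induces $z\mapsto-z$. The commutator $[a,b]$ lies in $N$ by the definition of $Q$, and it induces the translation by $\pm2z_0$. As $p$ is odd, the claim follows.\qed

\medskip
We now choose a pair of chambers $(x,y)\in X_1\times X_2$ with the following properties:
\begin{itemize}
\item[(1)] $x\in R_1$, and $y$ is generic for $Q$;
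\item[(2)] $x$ is generic for the lattice $\Gamma_y$ of $G_1$;
\item[(3)] $x$ is generic for $\Gamma_{\sigma_j(y)}$ for all $j\in S_2$, and $y$ is generic for $\Gamma_{\sigma_i(x)}$ for all $i\in S_1$.
\end{itemize}
To see that this is possible, let $(x,y)$ be the image of a base pair under a random element of $\Gamma\backslash(G_1\times G_2)$, the first base chamber being in $R_1$. For an open subgroup $P$ of $G_1$, density identifies this probability space with $(\Gamma\cap(P\times G_2))\backslash(P\times G_2)$. The latter maps $G_2$-equivariantly to the quotient of $G_2$ by the closure of $\Gamma\cap(P\times G_2)$. The same holds with the factors exchanged. Taking $P=P^+(R_1)$, we may choose the representative $(x,y)$ with $x\in R_1$, and $y$ is then a random chamber for $H$. Taking for $P$ the stabilizer of a chamber or a panel, we see that Lemma~\ref{lem:generic} also applies to each condition in (2) and (3). There are at most $2n+2$ conditions, and
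$$(2n+2)\cdot\frac{9n^2}{(3n)^3}=\frac23\Big(1+\frac1n\Big)<1.$$
So the required pair exists.

For spherical residues $\rho_1\subset X_1$ and $\rho_2\subset X_2$, the group $\Gamma_{\rho_1,\rho_2}$ is finite. By (F1), its kernels on $\rho_1$ and on $\rho_2$ are solvable.

\begin{claim}\label{cl:pprime}
The order of $\Gamma_{x,y}$ is prime to $p$.
\end{claim}

Finite subgroups of $\Gamma_y$ are solvable, so no panel of $X_1$ is full for $\Gamma_y$. By (2), the group $\Gamma_y\cap U(x)$ acts faithfully on the single chamber $x$. Hence it is trivial.\qed

\medskip
Say that $i\in S_1$ and $j\in S_2$ are \textbf{linked} if $\Gamma_{\sigma_i(x),\sigma_j(y)}$ induces a group containing $\PSL_2(q_1)$ on $\sigma_i(x)$, and a group containing $\PSL_2(q_2)$ on $\sigma_j(y)$.

\begin{claim}\label{cl:linked}
We have $q_1=q_2$, and the relation of being linked is the graph of a bijection $\tau\colon S_2\to S_1$.
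\end{claim}

Call $j\in S_2$ \emph{unipotent} if the group induced by $\Gamma_{x,\sigma_j(y)}$ on $\sigma_j(y)$ contains a translation group. Define unipotent elements of $S_1$ symmetrically. Since $N$ fixes $x$, Claim~\ref{cl:torsion} shows that some element of $S_2$ is unipotent.

\emph{A unipotent $j$ is linked to some $i$.} The group $\Gamma_{\sigma_j(y)}\cap U(x)$ is non-trivial. By (3), some panel $\sigma_i(x)$ is therefore full for $\Gamma_{\sigma_j(y)}$. So $\Phi=\Gamma_{\sigma_i(x),\sigma_j(y)}$ is not solvable, and neither is the group it induces on $\sigma_j(y)$. That group contains a translation group, hence it contains $\PSL_2(q_2)$. Thus $i$ and $j$ are linked. Moreover, both kernels of $\Phi$ coincide with its solvable radical. Comparing socles gives $\PSL_2(q_1)\cong\PSL_2(q_2)$, so $q_1=q_2=q$.

\emph{If $i$ and $j$ are linked and $j'$ is adjacent to $j$, then $j'$ is unipotent.} Put $\rho=R_{\{j,j'\}}(y)$ and $\Phi=\Gamma_{\sigma_i(x),\rho}$. The group induced by $\Phi$ on $\sigma_i(x)$ lies between $\PSL_2(q)$ and $\PGL_2(q)$, and the kernel is solvable. So $\PSL_2(q)$ is the only non-abelian composition factor of $\Phi$, and it occurs once. This excludes case (c) for the plane $\rho$. The point $\sigma_j(y)$ is full, and $y$ is regular for $\Gamma_{\sigma_i(x)}$. So we are in case (b), and the line $\sigma_{j'}(y)$ differs from $\ell_\infty$. The preimage in $\Phi$ of the group $\F_q^2$ of translations is solvable and normal. Hence it acts trivially on $\sigma_i(x)$, and in particular it fixes $x$. The translations parallel to $\sigma_{j'}(y)$ now show that $j'$ is unipotent.

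Both statements also hold with the factors exchanged. As the diagrams are connected, every element of $S_1$ and of $S_2$ is linked to some element on the other side. Suppose that $i$ is linked to two elements $j\neq j'$. By Lemma~\ref{lem:full}, the group $\Gamma_{\sigma_i(x),R_{\{j,j'\}}(y)}$ induces on $R_{\{j,j'\}}(y)$ a group containing $\PSL_3(q)$ or $\PSL_2(q)^2$. This is incompatible with its composition factors. The symmetric argument completes the proof.\qed

\begin{claim}\label{cl:local}
Let $\mathcal O=\Gamma\cdot(x,y)$. Let $J\subset S_2$ have one or two elements, and put $\rho_1=R_{\tau(J)}(x)$ and $\rho_2=R_J(y)$. Then $\tau$ identifies the diagrams of $J$ and $\tau(J)$, and $\mathcal O\cap(\rho_1\times\rho_2)$ is the opposition relation of a twinning between $\rho_1$ and $\rho_2$.
\end{claim}

Put $\Phi=\Gamma_{\rho_1,\rho_2}$. An element of $\Gamma$ which maps $(x,y)$ into $\rho_1\times\rho_2$ stabilizes both residues, so $\mathcal O\cap(\rho_1\times\rho_2)=\Phi\cdot(x,y)$. By Claim~\ref{cl:linked} and Lemma~\ref{lem:full}, the group induced by $\Phi$ on $\rho_k$ contains $L(\rho_k)$ for $k=1,2$. By (F3), it has socle $L(\rho_k)$ and no non-trivial solvable normal subgroup. Hence the two kernels of $\Phi$ coincide, and $L(\rho_1)\cong L(\rho_2)$. This proves the assertion on diagrams.

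The chambers of $\rho_k$ correspond to the Sylow $p$-subgroups of this common socle, and its panels correspond to the parabolic subgroups of semisimple rank one. We thus obtain a $\Phi$-equivariant bijection $\iota\colon\rho_2\to\rho_1$, which is an isomorphism of buildings up to a permutation of types. Two chambers of $\rho_1$ that are not opposite are fixed by a common root group. So $x$ and $\iota(y)$ are opposite, by Claim~\ref{cl:pprime}. It follows that $\Phi\cdot(x,y)$ corresponds under $\iota$ to the set of all opposite pairs of $\rho_1$.

It remains to compare types when $|J|=2$. For $j\in J$, the panels $\sigma_{\tau(j)}(x)$ and $\iota(\sigma_j(y))$ have a non-solvable common stabilizer. In $\PGL_3(q)$ and in $\PGL_2(q)^2$, this happens for two panels through opposite chambers only if the panels are opposite. So the types match as they do in the standard twinning of the spherical building $\rho_1$ with itself.\qed

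\medskip
By Claim~\ref{cl:local}, the map $\tau$ is an isomorphism of diagrams, and we use it to identify the types of $X_1$ and $X_2$. M\"uhlherr's theorem \cite{Mu98} concerns a non-empty relation $\mathcal O$ between the chambers of two thick buildings of the same type. It states that $\mathcal O$ is the opposition relation of a twinning provided that, for every $(x',y')\in\mathcal O$ and every $J$ with $|J|\leq2$, its restriction to $R_J(x')\times R_J(y')$ is the opposition relation of a twinning of these residues. Our relation $\mathcal O$ is a single $\Gamma$-orbit, so this hypothesis is Claim~\ref{cl:local}. A twinning is determined by its opposition relation, hence it is preserved by $\Gamma$. The group $\Gamma$ is transitive on opposite pairs by construction, and Claim~\ref{cl:pprime} gives the assertion on stabilizers.\qed

\end{document}
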